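# Volume gaps and linear stability for complex representations of hyperbolic 3-manifold groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bucher, Burger and Iozzi proved that the geometric representation of a hyperbolic 3-manifold group in $\mathrm{PSL}_n(\mathbb C)$ is the unique maximum of the Borel invariant. We show that, for a closed manifold $M$, every other representation misses the maximum by at least $c_n\operatorname{sys}(M)$, where $c_n>0$ depends only on $n$. As the systole tends to zero, the best constant is $\pi(n-1/n)$. For cusped manifolds we show that the loss of volume controls the distance to the geometric representation linearly. This proves a conjecture of Guilloux, with the optimal exponent.

## 1. Introduction

Let $M=\Gamma\backslash\mathbb H^3$ be an oriented hyperbolic 3-manifold of finite volume, and let $\operatorname{sys}(M)$ be the length of its shortest closed geodesic. Fix $n\ge2$. Put $G=\mathrm{PSL}_2(\mathbb C)$ and $H=\mathrm{PSL}_n(\mathbb C)$, and let $\iota:G\to H$ be the irreducible representation.

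A representation $\rho:\Gamma\to H$ is *geometric* if it is conjugate to $\iota|_\Gamma$. It is *boundary-unipotent* if it sends parabolic elements to unipotent elements, which is no condition when $M$ is closed. Let $\mathcal B(\rho)$ be the Borel invariant, and define the *deficit*
$$\delta(\rho)=I\operatorname{Vol}(M)-\mathcal B(\rho),\qquad I=\frac{n(n^2-1)}6 .$$
Since $\mathcal B(\bar\rho)=-\mathcal B(\rho)$, lower bounds for $\delta$ give two-sided bounds for $\mathcal B$.

### Previous results

The main theorem of Bucher–Burger–Iozzi [BBI] states that $\delta(\rho)\ge0$, with equality exactly for geometric $\rho$.

For closed $M$, the function $\mathcal B$ is locally constant [R] and so takes finitely many values. This gives a gap below the maximum, with no control of its dependence on $M$.

For cusped $M$, Guilloux [G] conjectured that $\delta$ is bounded away from zero outside any neighbourhood of $[\iota|_\Gamma]$ in its component of the character variety. Francaviglia–Savini [FS] proved this for $n=2$. For general $n$, Savini [S] treated finite-index subgroups of the reflection group of the regular ideal tetrahedron, assuming that the representations admit flag-valued boundary maps. Both results are qualitative.

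### New results

**Theorem A.** *There is $c_n>0$, depending only on $n$, such that (1) and (2) hold for every $M$ and every non-geometric $\rho$.*

1. *If $M$ is closed, then $\delta(\rho)\ge c_n\operatorname{sys}(M)$.*
2. *If $\rho$ is boundary-unipotent, then $\delta(\rho)\ge c_n\min\{1,\operatorname{sys}(M)\}$.*

*For small systole the best constant is as follows.*

3. *For every $\varepsilon>0$ there is $\ell(n,\varepsilon)>0$ such that, if $\operatorname{sys}(M)\le\ell(n,\varepsilon)$, every non-geometric boundary-unipotent $\rho$ satisfies*
$$\delta(\rho)\ge\Big(\pi\big(n-\tfrac1n\big)-\varepsilon\Big)\operatorname{sys}(M).$$
4. *Let $M_k$ be distinct Dehn fillings of a one-cusped hyperbolic manifold. For large $k$ there are $\rho_k:\pi_1M_k\to H$ with $\delta(\rho_k)/\operatorname{sys}(M_k)\to\pi(n-\frac1n)$.*

To my knowledge Theorem A is new even for $n=2$. In that case it sharpens the Gromov–Thurston theorem: a map $f:M\to M'$ of closed oriented hyperbolic 3-manifolds that is not homotopic to a covering satisfies
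$$\operatorname{Vol}(M)\ge|\deg f|\operatorname{Vol}(M')+c_2\operatorname{sys}(M).$$

Fix a finite generating set $\Sigma$ of $\Gamma$ and a left-invariant Riemannian distance $d$ on $H$. Put
$$\operatorname{dist}(\rho)=\inf_{h\in H}\max_{\gamma\in\Sigma}d\big(h^{-1}\rho(\gamma)h,\iota(\gamma)\big).$$

**Theorem B.** *For every $M$ and $n$ there is $c>0$ such that every $\rho:\Gamma\to H$ satisfies*
$$\delta(\rho)\ge c\min\{1,\operatorname{dist}(\rho)\}.$$
*If $M$ has cusps, $\operatorname{dist}(\rho)$ cannot be replaced by $\operatorname{dist}(\rho)^\alpha$ for any $\alpha<1$.*

Theorem B proves Guilloux's conjecture for all $M$ and $n$, on the whole character variety. His conditional theorem [G, Theorem 2] therefore becomes unconditional:

**Corollary C.** *For every cusped $M$ and every $n$, restriction to the peripheral subgroups maps the geometric component of the $\mathrm{PGL}_n(\mathbb C)$-character variety birationally onto its image.*

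The case $n=2$ of the corollary is due to Dunfield [D] and Klaff–Tillmann [KT].

The deficit is the integral of a nonnegative density. Using a local spectral gap, we show that this density controls the distance from the boundary map to a Veronese curve, as seen from each point of $\mathbb H^3$ (§3). If that distance is small everywhere, then $\rho$ is geometric (§4). Otherwise it is bounded below somewhere on every sphere about some point (§6). Near a short geodesic the boundary map converges to a monomial curve, whose deficit we compute exactly (§7). We do not estimate $c_n$ explicitly.

## 2. Notation and quoted results

We use the upper half-space model, with base point $o=(0,1)$ and stabilizer $K$. Let $\sigma$ be the $K$-invariant probability measure on $\mathbb P^1$. Haar measure on $G$ is normalized to project to hyperbolic volume. Write $\tau_z(w)=w+z$ and $a_t(w)=tw$, and let $\mathbb D$ be the unit disc.

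Let $\mathcal F$ be the variety of complete flags in $\mathbb C^n$, and let $\nu:\mathbb P^1\to\mathcal F$ be the $\iota$-equivariant Veronese map. Choose coordinates in which $\nu(\infty)$ is the standard flag, $\nu(0)$ is the opposite flag, and $\iota(\tau_z)=\exp(zX)$ with $X=\sum E_{i,i+1}$. We identify the upper unipotent group $N$ with the open cell $N\nu(0)$. Then $\nu(z)=\exp(zX)$, and $\iota(a_t)$ multiplies the $(i,j)$ entry by $t^{j-i}$.

We give $\mathcal F$ an $\iota(K)$-invariant Riemannian metric, and take the metric on $H$ to be right $\iota(K)$-invariant as well. Constants $c,C>0$ depend only on $n$ unless stated otherwise.

Let $D$ be the Bloch–Wigner function, so $D(z)$ is the signed volume of the ideal tetrahedron $(\infty,0,1,z)$. It has a unique, nondegenerate maximum $v_3$ at $\omega=e^{i\pi/3}$. Put $(\xi_0,\xi_1,\xi_2,\xi_3)=(\infty,0,1,\omega)$.

**(F1) The Goncharov cocycle** [BBI]. There is an alternating $H$-invariant Borel cocycle $B:\mathcal F^4\to\mathbb R$ with $|B|\le Iv_3$. For flags in general position,
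$$B(F_0,\dots,F_3)=\sum_{j_0+\dots+j_3=n-2}D(Z_J),$$
where $Z_J$ is the cross-ratio of the four lines defined by the $F_i^{j_i+1}$ in the plane $\mathbb C^n/\sum F_i^{j_i}$. The sum has $I$ terms. For $(\nu(\infty),\nu(0),\nu(1),\nu(z))$, all $Z_J$ equal $z$.

**(F2) General position** ([S, §2], refining [BBI, Lemma 15]). Put $\theta=I-B/v_3\ge0$. Every quadruple with sufficiently small $\theta$ is in general position.

A *boundary map* is a measurable map $\varphi:\mathbb P^1\to\operatorname{Prob}(\mathcal F)$. Let $\theta_\varphi(g)$ be the integral of $\theta$ against $\varphi(g\xi_0)\otimes\dots\otimes\varphi(g\xi_3)$.

**(F3) The integral formula** [BBI, proof of Theorem 1]. Every $\rho$ has an equivariant boundary map $\varphi$, and
$$\delta(\rho)=\int_{\Gamma\backslash G}\theta_\varphi(g)\,dg .$$

**(F4) Local spectral gap** [BIS, Theorem A]. Let $\Lambda=\mathrm{PGL}_2(\mathbb Q(\omega))$, a dense subgroup of $G$ with algebraic entries, and let $Q_0=\{g:d(o,go)\le1\}$. There is a finite set $\Lambda_0\subset\Lambda$ such that every $f\in L^2_{\rm loc}(G)$, with mean $f_0$ on $Q_0$, satisfies
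$$\int_{Q_0}|f-f_0|^2\le C\sum_{\lambda\in\Lambda_0}\int_{Q_0}|f(g\lambda)-f(g)|^2\,dg .$$
By summing over coordinates, this also holds for $f$ with values in a separable Hilbert space.

**(F5) Local coordinates** [MP]. Let $M$ be cusped, let $\tilde\iota:\Gamma\to\mathrm{SL}_n(\mathbb C)$ come from a lift of the holonomy, and choose a nontrivial peripheral element in each cusp. The $n-1$ nonconstant coefficients of the characteristic polynomials of these elements form local holomorphic coordinates on the character variety at $[\tilde\iota]$. Since $\tilde\iota$ is irreducible, nearby characters are represented by a holomorphic family of irreducible representations through $\tilde\iota$.

**(F6) Variation of volume** [PP, Theorem 1]. Consider a differentiable path of representations whose peripheral subgroups are differentiably conjugated to upper triangular form. In each cusp, let $u_i,v_i$ be the diagonal entries of trace-free logarithms of a suitably oriented peripheral basis. Then
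$$\dot{\mathcal B}=\sum_{\rm cusps}\sum_i\big(\operatorname{Re}u_i\operatorname{Im}\dot v_i-\operatorname{Re}v_i\operatorname{Im}\dot u_i\big).$$

## 3. The local estimate

Suppose that $F_0,F_1$ and the line $F_2^1$ are in general position. There is then a unique $\kappa(F_0,F_1,F_2)\in H$ carrying $(\nu(\infty),\nu(0),\nu(1)^1)$ to $(F_0,F_1,F_2^1)$. The map $\kappa$ is holomorphic and $H$-equivariant.

For a boundary map $\varphi$, define
$$\operatorname{err}(h,g)^2=\iint d\big(h^{-1}F,\nu(w)\big)^2\,d\varphi(gw)(F)\,d\sigma(w),\qquad \beta(go)=\inf_{h\in H}\operatorname{err}(h,g).$$
This defines a function $\beta$ on $\mathbb H^3$. For $g'$ in a fixed compact set, a change of variables gives
$$\operatorname{err}(h\iota(g'),gg')\le C\operatorname{err}(h,g),\tag{1}$$
with $C$ depending on that set.

**Lemma 3.1.** *If $\operatorname{err}(h,g)$ and $\operatorname{err}(h',g)$ are at most a sufficiently small $\varepsilon$, then $d(h,h')\le C\varepsilon$.*

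*Proof.* Fix three disjoint closed discs. Chebyshev's inequality gives a point $w_i$ in each disc and flags $F_i$ such that both $h^{-1}F_i$ and $h'^{-1}F_i$ are within $C\varepsilon$ of $\nu(w_i)$. Apply $\kappa$, which is Lipschitz near this compact family of Veronese triples. ∎

So wherever $\beta(go)$ is small, the infimum is attained. We call a minimizer $h(g)$ a *best fit*. By (1) and Lemma 3.1,
$$d\big(h(g'),\,h(g)\iota(g^{-1}g')\big)\le C\beta(go)\qquad\text{if }d(go,g'o)\le1.\tag{2}$$
If $\varphi$ is $\rho$-equivariant, we choose best fits with $h(\gamma g)=\rho(\gamma)h(g)$.

The next lemma is a quantitative form of Thurston's reflection argument, as used in [D, BBI, S].

**Lemma 3.2.** *For each finite $S\subset\mathbb P^1(\mathbb Q(\omega))$ there are a finite set $\Lambda_S\subset\Lambda$ and a constant $C_S$ with the following property. For every family of flags $(F_\zeta)_{\zeta\in\mathbb P^1(\mathbb Q(\omega))}$, some $h\in H$ satisfies*
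$$\max_{\zeta\in S}d\big(h^{-1}F_\zeta,\nu(\zeta)\big)^2\le C_S\sum_{\lambda\in\Lambda_S}\theta(F_{\lambda\xi_0},\dots,F_{\lambda\xi_3}).$$

*Proof.* Since $\mathcal F$ has finite diameter, we may assume that the right side is small.

First consider one quadruple $(F_0,\dots,F_3)$, indexed by $\xi_0,\dots,\xi_3$. By (F1) and (F2), it is in general position and $|Z_J-\omega|^2\le C\theta$ for every $J$. Normalize so that $\kappa(F_0,F_1,F_2)=1$.

In $\mathbb C^n/F_3^j$, the images of $F_0,F_1,F_2^1$ determine a basis up to a common scalar. The $Z_J$ with $(j_2,j_3)=(0,j)$ are the ratios of consecutive coordinates of the line $F_3^{j+1}/F_3^j$. They therefore determine $F_3$ step by step. In the same way, the $Z_J$ with $j_3=0$ then determine $F_2$. Each step is holomorphic near the Veronese configuration, so $d(F_i,\nu(\xi_i))^2\le C\theta$.

Now consider the tessellation by regular ideal tetrahedra that contains $(\xi_0,\dots,\xi_3)$. Its vertex set is $\mathbb P^1(\mathbb Q(\omega))$, and its tetrahedra are $\Lambda$-translates of this one. Choose finitely many tetrahedra, connected through faces, whose vertices include $S$. The first step gives an element $h$ for each of them. Applying $\kappa$ to a common face shows that the elements for adjacent tetrahedra agree up to a constant times the sum of their errors. Any one of these elements satisfies the conclusion. ∎

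**Proposition 3.3.** *There are $R_0$ and $C$ such that, for every boundary map and every $x\in\mathbb H^3$,*
$$\beta(x)^2\le C\int_{\{g:\ d(x,go)\le R_0\}}\theta_\varphi(g)\,dg .$$

*Proof.* We may take $x=o$. Choose $f\in C_c^\infty(H)$ with a unique maximum, and put $\Psi(h)=f(h^{-1}\,\cdot)\in L^2(H)$. Then $\Psi$ is an equivariant injective immersion, and distant points have orthogonal images. Hence
$$\|\Psi(h)-\Psi(h')\|\asymp\min\{1,d(h,h')\}.$$

Enlarge $\Lambda_0$ to contain the identity and the element $\lambda_*$ sending $(\infty,0,1)$ to $(2,3,4)$. Let $S=\Lambda_0\{\infty,0,1\}$ and $\Theta(g)=\sum_{\lambda\in\Lambda_S}\theta_\varphi(g\lambda)$.

For given $g$, take independent random flags $F_\zeta$ with laws $\varphi(g\zeta)$, and set
$$\kappa_{g,\lambda}=\kappa(F_{\lambda\infty},F_{\lambda0},F_{\lambda1})\,\iota(g\lambda)^{-1},$$
where $\kappa$ is taken to be $1$ when it is undefined. Then $\kappa_{g,\lambda}$ has the same law as $\kappa_{g\lambda,1}$.

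Let $g\in Q_0$. When Lemma 3.2 holds with a small error $\varepsilon$, all the $\kappa_{g,\lambda}$ with $\lambda\in\Lambda_0$ come from generic triples and lie within $C\varepsilon$ of $h\iota(g)^{-1}$. So the probability that one of these triples is non-generic is at most $C\Theta(g)$, and
$$\mathbb E\|\Psi(\kappa_{g,\lambda})-\Psi(\kappa_{g,1})\|^2\le C\Theta(g)\qquad(\lambda\in\Lambda_0).$$

Put $\Phi(g)=\mathbb E\Psi(\kappa_{g,1})$. The last inequality gives $\|\Phi(g\lambda)-\Phi(g)\|^2\le C\Theta(g)$. It also bounds the variance of $\Psi(\kappa_{g,1})$ by $C\Theta(g)$, because $\kappa_{g,\lambda_*}$ and $\kappa_{g,1}$ are independent. By (F4), some vector $\Phi_0$ satisfies
$$\int_{Q_0}\mathbb E\|\Psi(\kappa_{g,1})-\Phi_0\|^2dg\le C\int_{Q_0}\Theta .$$
Choose a value $h_0$ of $\kappa_{g,1}$ at which the squared norm is at most its average. Then
$$\int_{Q_0}\mathbb E\min\{1,d(\kappa_{g,1},h_0)\}^2dg\le C\int_{Q_0}\Theta .$$

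For a generic triple we have $F_\infty=\kappa_{g,1}\nu(g\infty)$. Also $g\mapsto g\infty$ sends Haar measure on $Q_0$ to a multiple of $\sigma$. Hence $\operatorname{err}(h_0,1)^2\le C\int_{Q_0}\Theta$, which proves the proposition. ∎

Fix a Margulis constant $\mu<1$, and let $\operatorname{mult}(x)=\#\{\gamma\in\Gamma:d(x,\gamma x)<\mu\}$. Covering a ball by sets of diameter less than $\mu$ shows that at most $C\operatorname{mult}(x)$ elements move $x$ by at most $2R_0$. For an equivariant boundary map, (F3) and Proposition 3.3 therefore give
$$\beta(x)^2\le C\operatorname{mult}(x)\,\delta(\rho).\tag{3}$$

In the thick part, $\operatorname{mult}=1$. In a Margulis tube with core length $\ell$, at distance $r$ from the core,
$$\operatorname{mult}(x)\le1+\frac C{\ell\cosh r}.\tag{4}$$
This follows from $\sinh\frac12d(x,\gamma^jx)\ge\cosh r\,\sinh\frac12|j|\ell$, where $\gamma$ generates the group of the tube.

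When working in a cusp, we normalize its Margulis horoball to be $\{t>1\}$. The shortest peripheral translation is then $\tau_{b_0}$ for a universal $b_0>0$, and $\operatorname{mult}(z,t)\le Ct^2$ for $t\ge1$.

## 4. A criterion for being geometric

Let $U$ be $\mathbb P^1$ or an open round disc, and let $\Omega\subset\mathbb H^3$ be its convex hull. A *frame with error* $\varepsilon:\Omega\to[0,\infty)$ is a map $h:\{g:go\in\Omega\}\to H$, not necessarily continuous, such that
$$d\big(h(g'),h(g)\iota(g^{-1}g')\big)\le\varepsilon(go)\qquad\text{whenever }d(go,g'o)\le1.$$
By (2), best fits form a frame with error $C\beta$ when $\beta$ is small. A *regular curve* is the osculating flag curve of a holomorphic curve in $\mathbb P^{n-1}$ with nowhere vanishing Wronskian.

**Lemma 4.1.** *Let $h$ be a frame with $\sup\varepsilon$ sufficiently small.*

(a) *Suppose that $h$ consists of best fits for $\varphi$, that $\varepsilon=C\beta$, and that $\beta(x)\to0$ whenever $x\in\Omega$ tends to a point of $U$. Then $\varphi$ is almost everywhere on $U$ the Dirac mass at a regular curve.*

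(b) *Suppose that $U=\mathbb P^1$ and $h(\gamma g)=\rho(\gamma)h(g)$ for all $\gamma\in\Gamma$. Then $\rho$ is geometric.*

*Proof.* **The limit map.** We use a contraction argument of the kind familiar from structural stability. Let $a=a_{1/2}$. Let $\mathbb B\subset N$ be a closed Euclidean ball about $1=\nu(0)$ whose interior contains $\nu(\overline{\mathbb D})$. For $v\in H$ near $1$, the map $\iota(a)v$ sends $\mathbb B$ into itself, is $\frac23$-Lipschitz there, and moves the centre by $O(d(v,1))$.

Suppose that $go\in\Omega$ and $g0\in U$. Each $h(ga^j)^{-1}h(ga^{j+1})$ has the form $\iota(a)v$. So the sets $h(ga^j)\mathbb B$ are nested and shrink to a flag $P(g)$, and
$$d\big(h(g)^{-1}P(g),\nu(0)\big)\le C\sum_{j\ge0}(2/3)^j\varepsilon(ga^jo).$$

If $g'0=g0$, the rays through $g'a^jo$ and $ga^jo$ are asymptotic. After a shift of index, these points are eventually within distance $1$. The frame inequality then puts $h(g'a^{j'})\nu(0)$ in $h(ga^j)\mathbb B$, where $j'$ is the shifted index. Thus $P(g')=P(g)$, and we may write $P(g)=\psi(g0)$.

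Replacing $g$ by $gk$ with $k\in K$ gives, whenever $go\in\Omega$ and $gw\in U$,
$$d\big(h(g)^{-1}\psi(gw),\nu(w)\big)\le C\varepsilon^*(go),\qquad \varepsilon^*(x):=\sup_{y\in\Omega}\varepsilon(y)e^{-d(x,y)/2}.\tag{5}$$
Here we used $\frac23\sqrt2<1$.

**Regularity.** Choose a point of $U$. Change coordinates in $G$ and $H$ so that this point is $\infty$ and $\psi(\infty)=\nu(\infty)$. Let $g=\tau_za_r$, with $g\overline{\mathbb D}\subset U$.

By (5) with $w=\infty$, the element $h(g)$ is within $C\varepsilon^*(go)$ of an upper triangular element. Let $T$ be the diagonal part of that element. Applying (5) for $|w|\le1$ shows that $\psi$ takes values in $N$ on $g\overline{\mathbb D}$. Writing $u$ for this $N$-valued map, we get
$$u(z)^{-1}u(z+rw)=T\big(\exp(wX)+O(\varepsilon^*(go))\big)T^{-1},\qquad |w|\le1.\tag{6}$$
In particular, the superdiagonal entries $y_i=u_{i,i+1}$ satisfy
$$y_i(z+rw)-y_i(z)=T_i\big(w+O(\varepsilon^*(go))\big),\qquad T_i=T_{ii}/T_{i+1,i+1}.\tag{7}$$

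Comparing the radii $r$ and $r/2$ in (7) shows that $T_i\to0$ as $r\to0$. So $\psi$ is continuous, by (6). Taking $|w|=1$ in (7) shows that $y_i$ is locally injective and orientation preserving, with linear dilatation at $z$ at most $1+C\limsup_{r\to0}\varepsilon^*(z,r)$. By the metric definition of quasiconformality, $y_i$ is locally quasiconformal.

Suppose that all the $y_i$ are holomorphic. Then $y_i'\ne0$ and $T_i=O(r)$, so the entries of (6) above the superdiagonal are $O(r^2)$. Hence $u$ is complex differentiable, with
$$u^{-1}u'=\sum_iy_i'E_{i,i+1}.\tag{8}$$
This says that $\psi$ is a regular curve.

**Proof of (a).** Here $\varepsilon^*(x)\to0$ as $x$ tends to a point of $U$. So the $y_i$ are conformal and $\psi$ is regular. By Chebyshev's inequality, all but a proportion $O(\beta(ga^jo)^2)$ of the mass of $\varphi$ over $ga^j\mathbb D$ lies in $h(ga^j)\mathbb B$. These sets shrink to $\psi(g0)$. Lebesgue differentiation now shows that $\varphi(z)$ is the Dirac mass at $\psi(z)$ for almost every $z\in U$.

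**Proof of (b).** We use Mostow's ergodicity argument. The map $\psi$ is $\rho$-equivariant. For $g\in G$, apply the construction above to $\psi\circ g$ at the point $\infty$. Now (7) holds for all $z$ and $r$, so we obtain quasiconformal homeomorphisms $y_i^g$ of $\mathbb C$. They are well defined up to postcomposition with complex affine maps.

Let $\mu_i(g)$ be the Beltrami coefficient of $y_i^g$ at $0$. This is a measurable function, defined almost everywhere on $\Gamma\backslash G$. It is invariant under right multiplication by $a_t$ for $t>0$, so it is almost everywhere constant by Moore's ergodicity theorem. Right multiplication by the rotation $w\mapsto e^{i\alpha}w$ multiplies it by $e^{-2i\alpha}$, so the constant is $0$.

By Fubini's theorem, for some $g$ all the $y_i^g$ are conformal, hence affine. Then (8) gives $\psi=h_0\nu$ for some $h_0\in H$. Equivariance gives $\rho(\gamma)h_0\nu=h_0\iota(\gamma)\nu$, and therefore $\rho(\gamma)=h_0\iota(\gamma)h_0^{-1}$. ∎

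**Proposition 4.2.** *There is $\varepsilon_1>0$, depending only on $n$, with the following property. If $\rho$ is boundary-unipotent and has an equivariant boundary map with $\beta\le\varepsilon_1$ outside the open Margulis horoballs, then $\rho$ is geometric.*

*Proof.* By Lemma 4.1(b), it suffices to extend the best fits equivariantly over the horoballs, with error $C\varepsilon_1$.

Normalize a horoball to be $\{t>1\}$, with translation lattice $L$. The element $h(\tau_z)^{-1}\rho(\tau_{b_0})h(\tau_z)$ is unipotent and $L$-periodic in $z$. By (2), it is within $C\varepsilon_1$ of $\exp(b_0X)$. The regular unipotent class is an embedded orbit and is open in the set of unipotent elements. So we can choose $L$-periodic elements $v_z$ with $d(v_z,1)\le C\varepsilon_1$ such that $h_z=h(\tau_z)v_z$ satisfies
$$h_z^{-1}\rho(\tau_{b_0})h_z=\exp(b_0X).$$

After conjugating $\rho$, we may assume that $h_0=1$. All the $h_z$ then lie in the centralizer of $\exp(b_0X)$, which is the abelian group $\exp\langle X,X^2,\dots,X^{n-1}\rangle$. Write $h_z=\exp(zX+Y(z))$. By (2),
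$$\|Y(z)-Y(z')\|\le C\varepsilon_1(1+|z-z'|).$$

For $g=\tau_za_tk$ with $t>1$ and $k\in K$, define
$$h(g)=h_z\iota(a_tk)=\exp(Y(z))\,\iota(g).$$
This is $L$-equivariant. If $g'=\tau_{z'}a_{t'}k'$ with $t'>1$ and $d(go,g'o)\le1$, then $|z-z'|\le Ct'$, and
$$\big(h(g)\iota(g^{-1}g')\big)^{-1}h(g')=\exp\Big(\operatorname{Ad}\iota(a_{t'}k')^{-1}\big(Y(z')-Y(z)\big)\Big).$$
Since $\operatorname{Ad}\iota(a_{t'})^{-1}X^j=t'^{-j}X^j$, this is within $C\varepsilon_1$ of $1$. At $t=1$ the formula agrees with the best fits up to $C\varepsilon_1$, so the frame inequality also holds across the horosphere. Do this for one horoball in each $\Gamma$-orbit and extend equivariantly. ∎

**Proof of Theorem A(2).** By Proposition 4.2, some point $x$ outside the horoballs has $\beta(x)>\varepsilon_1$. By (3) and (4),
$$\varepsilon_1^2\le C\big(1+1/\operatorname{sys}(M)\big)\,\delta(\rho).\qquad∎$$

## 5. Linear stability

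We prove the inequality in Theorem B. Optimality is proved in §8. In this section constants may depend on $M$ and $\Sigma$. The closed case follows from Theorem A(2), so let $M$ have cusps. We may assume that $\delta=\delta(\rho)$ is small.

By (3), $\beta(o)\le C\sqrt\delta$. Let $h$ be a best fit at $1$. For $\gamma\in\Sigma$, both $\rho(\gamma)h$ and $h\iota(\gamma)$ have error at most $C\sqrt\delta$ at $\gamma$. Lemma 3.1 gives
$$\operatorname{dist}(\rho)\le C\sqrt\delta .$$
This settles the case $\delta=0$. It also shows that a conjugate of $\rho$ lifts to a representation $\tilde\rho$ close to $\tilde\iota$. Indeed, lifts of the generators close to their $\tilde\iota$-images send each of finitely many relators to a central element near $1$, hence to $1$.

To improve the exponent, normalize a cusp as in §3 and let $\gamma=\tau_{b_0}$. Fix a small $\eta>0$, independent of $\rho$, and put $t=\eta\delta^{-1/2}$. By (3), $\beta(a_to)\le C\eta$. Let $h$ now be a best fit at $a_t$, and put $A=h^{-1}\rho(\gamma)h$.

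Since $\gamma^ja_t=a_t\tau_{jb_0/t}$, inequality (2) gives $d(A^j,1)\le C\eta$ for $0\le j\le\eta t$. For small $\eta$ these powers stay in a small exponential chart, so $\log A^j=j\log A$ by induction. Hence $A=\exp Y$ with $\operatorname{tr}Y=0$ and $\|Y\|\le C\sqrt\delta$.

The lift $\tilde\rho(\gamma)$ is conjugate to $\exp Y$ times an $n$th root of unity. Since $\tilde\rho$ is close to $\tilde\iota$, this root of unity is the eigenvalue $\pm1$ of $\tilde\iota(\gamma)$. For each $k$,
$$\operatorname{tr}\Lambda^k(\exp Y)=\binom nk+\binom{n-1}{k-1}\operatorname{tr}Y+O(\|Y\|^2)=\binom nk+O(\delta).$$

Applying this in every cusp, we find that the coordinates (F5) of $\tilde\rho$ differ from those of $\tilde\iota$ by $O(\delta)$. The member of the holomorphic family in (F5) with these coordinates is within $O(\delta)$ of $\tilde\iota$ on $\Sigma$. It is irreducible and has the same character as $\tilde\rho$, so it is conjugate to $\tilde\rho$. Therefore $\operatorname{dist}(\rho)\le C\delta$. ∎

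## 6. A maximum principle, and large systole

**Proposition 6.1.** *For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. For any boundary map, if $\beta\le\varepsilon'$ on a sphere of any radius about $x$, then $\beta(x)\le\varepsilon$.*

*Proof.* Consider a sequence of boundary maps and of spheres $\mathbb S$ about $o$ with $\sup_{\mathbb S}\beta\to0$. We suppress the index, and $o(1)$ refers to this sequence. We must show that $\beta(o)\to0$.

By (1), we may assume that the radius $r$ tends to infinity. Also by (1), $\beta=o(1)$ on each fixed neighbourhood of $\mathbb S$. Put $s=e^{-r}$ and $\mathcal G=Ka_s$, so that $\mathcal Go=\mathbb S$.

**Step 1: a continuous approximation.** Cover $\mathbb P^1$ by discs $g_\alpha\mathbb D$ with $g_\alpha\in\mathcal G$, and take a subordinate partition of unity $(\chi_\alpha)$. For $g\in\mathcal G$, the elements $h(g_\alpha)\iota(g_\alpha^{-1}g)$ with $\chi_\alpha(g0)>0$ are $o(1)$-close to $h(g)$, by (2). Let $\tilde h(g)$ be their Riemannian centre of mass, with weights $\chi_\alpha(g0)$.

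The metric on $H$ is right $\iota(K)$-invariant, so $\tilde h(g)\iota(g)^{-1}$ depends only on $g0$. It defines a continuous map $W:\mathbb P^1\to H$. Put $\psi(z)=W(z)\nu(z)$. Since $\pi_2(H)=0$, the map $\psi$ is homotopic to $\nu$. By (2),
$$d\big(h(g)^{-1}\psi(gw),\nu(w)\big)=o(1),\tag{9}$$
uniformly for $g\in\mathcal G$ and $w$ in compact subsets of $\mathbb C$.

**Step 2: (9) holds uniformly for all $w\in\mathbb P^1$.** Identify $(\mathbb C^n)^*$ with the polynomials of degree less than $n$, by evaluation on the Veronese curve. Fix $1\le i<n$. For a flag $F$, let $P_F$ be the Wronskian of the annihilator of $F^{n-i}$, scaled to have norm one. It has degree at most $i(n-i)$, and it vanishes at $w$ exactly when $\nu(w)^i$ is not transverse to $F^{n-i}$. In particular, $P_{\nu(0)}$ is a multiple of $w^{i(n-i)}$.

Let $\eta\in\mathbb P^1$ and $F=\psi(\eta)$. The determinant $f(z)$ of the projection $\psi(z)^i\to\mathbb C^n/F^{n-i}$ is a continuous section of a line bundle on $\mathbb P^1$. This bundle has degree $i(n-i)$, because $\psi$ is homotopic to $\nu$. By (9), in a suitable trivialization over any fixed disc in the chart $g\in\mathcal G$,
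$$f(gw)=P_{h(g)^{-1}F}(w)+o(1).$$

These polynomials lie in a compact family of nonzero polynomials. By Rouché's theorem in its winding number form, the zeros of $f(g\,\cdot)$ and those of the polynomial are $o(1)$-close to each other on bounded sets. So each component of the spherical $s$-neighbourhood of $f^{-1}(0)$ has diameter $O(s)$. The index of $f$ on such a component is the number of zeros of the corresponding polynomial in it, and is therefore positive.

Taking $g0=\eta$ shows that the component containing $\eta$ has index $i(n-i)$. This is the total degree, so there are no other components.

Now let $g\in\mathcal G$ and $\eta$ vary along the sequence with $g^{-1}\eta\to\infty$, and let $F'$ be a limit point of $h(g)^{-1}\psi(\eta)$. By the last paragraph, $P_{F'}$ has no zero in $\mathbb C$, so it is constant. An $i$-dimensional space of polynomials with constant Wronskian consists of the polynomials of degree less than $i$. This holds for each $i$, so $F'=\nu(\infty)$, which proves Step 2.

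By (2), estimate (9) now holds for all $w\in\mathbb P^1$ and all $g$ with $go$ at bounded distance from $\mathbb S$.

**Step 3: the superdiagonal entries.** Normalize so that $\psi(\infty)=\nu(\infty)$, and put $t(z)=s(1+|z|^2)$. The element $k(w)=(w+z)/(1-\bar zw)$ of $K$ satisfies
$$ka_s(w)=z+t(z)\,\frac{w}{1-\bar zsw}.$$
So $\tau_za_{t(z)}o$ is at bounded distance from $\mathbb S$ for $|z|\le4/s$. As in Lemma 4.1, we may write $\psi=u$ in this region. Formulas (6) and (7) hold at radius $t(z)$, for bounded $w$, with error $o(1)$.

Subdivide the square $[-2/s,2/s]^2$ dyadically into squares of side comparable to $t(z)$. Adjacent squares have comparable size, so coning from their centres gives a triangulation with angles bounded below. Let $Y_i$ be the piecewise affine interpolation of $y_i$. By (7), it is orientation preserving with dilatation $1+o(1)$ on each triangle.

Formula (7) at $z=1/s$ shows that $Y_i$, after rescaling, is $o(1)$-close to a complex affine map on the whole square. By the argument principle, $Y_i$ is injective on the concentric square of half the size. So $Y_i$ is a $(1+o(1))$-quasiconformal embedding of domains that exhaust $\mathbb C$.

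Compactness of normalized quasiconformal maps now gives
$$\frac{y_i(z+w(z'-z))-y_i(z)}{y_i(z')-y_i(z)}=w+o(1),\tag{10}$$
uniformly for bounded $z,z',w$ with $|z-z'|\ge s$. Indeed, this holds for $Y_i$. By (7), at a bounded point $|y_i-Y_i|$ is $o(1)$ times the oscillation of $Y_i$ on the disc of radius $s$ about that point, so it holds for $y_i$ too.

**Step 4: the other entries.** We use a halving argument, as in the sewing lemma for rough paths. For $z,z'$ in a fixed disc with $|z-z'|\ge s$, put
$$R_{ij}(z,z')=\frac{\big(u(z)^{-1}u(z')\big)_{ij}}{\prod_{l=i}^{j-1}\big(y_l(z')-y_l(z)\big)}.$$
We claim that $R_{ij}\to1/(j-i)!$ uniformly. This is trivial for $j-i\le1$, and it follows from (6) when $s\le|z-z'|\le2s$.

Argue by induction on $k=j-i\ge2$. Let $|z-z'|>2s$, and let $z''$ be the midpoint. Matrix multiplication and (10) give
$$R_{ij}(z,z')=\sum_{l=i}^j\big(2^{-k}+o(1)\big)R_{il}(z,z'')R_{lj}(z'',z').$$
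Since $\sum_{b=0}^k2^{-k}/(b!(k-b)!)=1/k!$, the error in $R_{ij}(z,z')$ is at most $2^{1-k}+o(1)$ times the larger error on the two halves, plus $o(1)$. As $2^{1-k}\le\frac12$, repeated halving proves the claim.

Normalize by an upper triangular element so that $u(0)=1$ and $y_i(1)=1$. The claim and (10) give $\psi(z)\to\nu(z)$ for bounded $z$ with $|z|\ge s$. They also give $T_i\to0$ in (7) at radius $s$.

Let $b$ be the upper triangular element close to $h(\tau_za_s)$ that was used in (6). Then $b\mathbb B$ contains $\psi(z)$ and has diameter $o(1)$. It carries all but a proportion $o(1)$ of the mass of $\varphi$ over $z+s\mathbb D$. Averaging over $z$ shows that $\varphi\to\nu$ in measure. Hence $\beta(o)\to0$. ∎

**Proof of Theorem A(1).** By Proposition 4.2, there is $x$ with $\beta(x)>\varepsilon_1$. By Proposition 6.1, every sphere about $x$ contains a point where $\beta>\varepsilon'$, with $\varepsilon'$ depending only on $n$. By Proposition 3.3, the integral of $\theta_\varphi$ over the $R_0$-ball about such a point is at least $c$.

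Use the spheres of radii $3R_0,6R_0,\dots$, up to $\operatorname{sys}(M)/2-R_0$. The resulting balls are disjoint and lie in a ball that embeds in $M$. By (F3),
$$\delta(\rho)\ge c\left\lfloor\frac{\operatorname{sys}(M)/2-R_0}{3R_0}\right\rfloor .$$
Together with A(2), this proves A(1). ∎

## 7. The sharp constant

For integers $m_1>\dots>m_n=0$, let $\varphi_m:\mathbb C^*\to\mathcal F$ be the osculating flag curve of $[z^{m_1}:\dots:z^{m_n}]$. Put $\|m\|^2=\sum(m_i-\bar m)^2$, where $\bar m$ is the mean. For $m^0=(n-1,\dots,0)$, the curve $\varphi_{m^0}$ is a diagonal translate of $\nu$, and $\|m^0\|^2=I/2$.

The function $\theta_{\varphi_m}$ is left invariant under dilations. Its integral per unit length of the axis $(0,\infty)$ is
$$E(m)=\int_{\langle a_e\rangle\backslash G}\theta_{\varphi_m}(g)\,dg .$$

**Proposition 7.1.** $E(m)=\pi\big(\|m\|^2-\|m^0\|^2\big)$.

*Proof.* In this proof constants may depend on $m$, and $dp$, $dt$ denote area measure.

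**Reduction to one face.** Put $(p,q)=(g^{-1}\infty,g^{-1}0)$ and $t=1/(q-p)$. Up to a common factor, the points $g\xi_0,g\xi_1,g\xi_2$ are
$$z_0=1,\qquad z_1=\frac qp=1+\frac1{pt},\qquad z_2=\frac{1-q}{1-p}=1-\frac1{(1-p)t}.$$
Define the bounded function
$$b(p,q)=I\,D(p)-B\big(\varphi_m(z_0),\varphi_m(z_1),\varphi_m(z_2),\nu(\infty)\big).$$

Let $V\subset G$ be the Klein four-group of rotations of the tetrahedron $(\xi_0,\dots,\xi_3)$. The flag $\nu(\infty)$ is fixed by diagonal matrices, so the cocycle identity gives
$$v_3=\sum_{k\in V}D(kp),\qquad v_3\,\theta_{\varphi_m}(g)=\sum_{k\in V}b(kp,kq).\tag{11}$$

Let $x_+=(w_+,\varrho)$ be the centre of this tetrahedron, and let $x_-=(w_-,\varrho)$ with $w_-=\bar w_+$. Put
$$P_\pm(p)=\frac{\varrho}{|p-w_\pm|^2+\varrho^2}.$$
The distance $d$ from $x_\pm$ to the geodesic $(p,q)$ satisfies $\cosh^{-2}d=|p-q|^2P_\pm(p)P_\pm(q)$. Completing the square shows that $d\le R$ exactly when $t$ lies in the disc $\mathbb D_\pm(p)$ with centre $\partial\log P_\pm(p)$ and radius $P_\pm(p)\sinh R$.

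Haar measure on $\langle a_e\rangle\backslash G$ projects to a multiple of the invariant measure $dp\,dq/|p-q|^4=dp\,dt$. The multiple is $1/\pi$, because $\int P_\pm^2\,dp=\pi$ and a tube of length one and radius $R$ has volume $\pi\sinh^2R$.

The group $V$ fixes $x_+$, and $b(\bar p,\bar q)=-b(p,q)$. Monotone convergence and (11) therefore give
$$E(m)=\frac2{\pi v_3}\lim_{R\to\infty}\int_{\mathbb C}A_R(p)\,dp,\qquad A_R(p)=\Big(\int_{\mathbb D_+(p)}-\int_{\mathbb D_-(p)}\Big)b\,dt .\tag{12}$$

**Expansion of $b$.** Put $\lambda_i=m_i-(n-i)$. Let $S_j$ be the Schur polynomial of $(\lambda_{j+1},\dots,\lambda_n)$ in $n-j$ variables, and let $\bar\lambda_j$ be the mean of these entries. By symmetry and homogeneity, each first partial derivative of $\log S_j$ at $(1,\dots,1)$ equals $\bar\lambda_j$.

Use successive derivatives of the curve as a basis adapted to $\varphi_m(z_i)$, and the standard basis for $\nu(\infty)$. For $k_0+\dots+k_3=n$, let $\Delta_k$ be the determinant formed from the first $k_i$ vectors of the $i$th basis. By the bialternant formula, $\Delta_k$ is its value for $m^0$ multiplied by $S_{k_3}$, evaluated at $z_0,z_1,z_2$ repeated $k_0,k_1,k_2$ times. Moreover
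$$Z_J=\pm\frac{\Delta_{J+e_0+e_2}\,\Delta_{J+e_1+e_3}}{\Delta_{J+e_0+e_3}\,\Delta_{J+e_1+e_2}},$$
where the $e_i$ are unit multi-indices, and $Z_J=p$ when $m=m^0$.

It follows that $Z_J=p\,Q_J(z_1,z_2)$, where $Q_J$ is rational, regular at $(1,1)$ and equal to $1$ there. With $j=j_3$ and $d_j=\bar\lambda_j-\bar\lambda_{j+1}$, the linear part of $\log Q_J$ is $-d_j(z_1-1)$. Hence $Z_J=p-d_j/t+O(|t|^{-2})$.

There are $\binom{n-j}2$ indices $J$ with $j_3=j$. Set
$$\alpha_1=\sum_{j=0}^{n-2}\binom{n-j}2d_j,\qquad\alpha_2=\sum_{j=0}^{n-2}\binom{n-j}2d_j^2 .$$
Locally uniformly for $p\in\mathbb C\setminus\{0,1\}$, and for some coefficient $\gamma(p)$, Taylor's formula gives
$$b=2\alpha_1\operatorname{Re}\frac{\partial D(p)}t-\alpha_2\frac{\partial\bar\partial D(p)}{|t|^2}+\operatorname{Re}\frac{\gamma(p)}{t^2}+O(|t|^{-3}).\tag{13}$$

Over a disc with centre $t_0$ that contains $0$, the integral of $1/t$ is $\pi\bar t_0$, and the principal value integral of $1/t^2$ is $0$. Putting $L=\log(P_+/P_-)$, we obtain
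$$A_R(p)\longrightarrow2\pi\Big(\alpha_1\operatorname{Re}(\partial D\,\bar\partial L)-\alpha_2\,L\,\partial\bar\partial D\Big).\tag{14}$$

**Passing to the limit in (12).** The rotation that cyclically permutes $\infty,0,1$ preserves $b$, the points $x_\pm$ and the measure $dp\,dt$. So it suffices to treat $p$ near $0$. There the symmetric difference of the two discs lies in an annulus $|t|\asymp e^R$.

First let $|p|\ge C_1e^{-R}$, with $C_1$ large. Then $(z_1,z_2)$ is near $(1,1)$. For $k=1,2,3$, the $k$th derivatives of $D$ near $0$ are $O(|z|^{1-k}\log\frac1{|z|})$. So the $k$th derivatives of $b$ in the variable $1/t$ are $O(|p|^{1-k}\log\frac1{|p|})$. Integrating the linear term of (13) exactly, and the other terms in absolute value, gives
$$|A_R(p)|\le C\Big(1+\frac1{|p|}+\frac{e^{-R}}{|p|^2}\Big)\log\frac1{|p|}\le\frac C{|p|}\log\frac1{|p|}.$$
This bound is integrable, so dominated convergence applies.

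For $|p|\le C_1e^{-R}$, substitute $(p,t)=(e^{-R}p',e^Rt')$. This preserves the measure, and $(p',t')$ stays in a bounded set. For almost every $(p',t')$, the numbers $Q_J(z_1,z_2)$ have finite limits, so $Z_J\to0$ and $b\to0$. By bounded convergence, this region contributes nothing in the limit.

**Evaluation.** The function $L$ is smooth on $\mathbb P^1$, and $\partial\bar\partial L=P_-^2-P_+^2$. The probability measure $P_+^2dp/\pi$ is $V$-invariant, so (11) and conjugation give $\int DP_\pm^2\,dp=\pm\pi v_3/4$. The second derivatives of $D$ are integrable, so we may integrate by parts:
$$\int\operatorname{Re}(\partial D\,\bar\partial L)=-\int L\,\partial\bar\partial D=-\int D\,\partial\bar\partial L=\frac{\pi v_3}2 .$$
By (12) and (14),
$$E(m)=2\pi(\alpha_1+\alpha_2)=\pi\sum_{j=0}^{n-2}(n-j)(n-j-1)\Big(\big(d_j+\tfrac12\big)^2-\tfrac14\Big).$$

Let $\bar m_j$ be the mean of $m_{j+1},\dots,m_n$. Then $d_j+\frac12=\bar m_j-\bar m_{j+1}$. Removing one entry at a time from a sum of squared deviations gives
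$$\|m\|^2=\sum_{j=0}^{n-2}(n-j)(n-j-1)(\bar m_j-\bar m_{j+1})^2 .$$
Applying this identity to $m$ and to $m^0$ completes the proof. ∎

If $m\ne m^0$, then $m_k-m_{k+1}\ge2$ for some $k$. Since $\|m\|^2=\frac1n\sum_{i<j}(m_i-m_j)^2$,
$$\|m\|^2-\|m^0\|^2\ge\frac1n\sum_{i\le k<j}\big(2(j-i)+1\big)=\frac{k(n-k)(n+1)}n\ge n-\frac1n .\tag{15}$$
Equality holds throughout for $m=(n,n-2,n-3,\dots,0)$.

**Proof of Theorem A(3).** Suppose that $\operatorname{sys}(M_k)\to0$, and let $\rho_k$ be non-geometric and boundary-unipotent, with deficit $\delta_k$ and boundary map $\varphi_k$. We must show that $\liminf\delta_k/\operatorname{sys}(M_k)\ge\pi(n-\frac1n)$. We may assume that this ratio converges to a finite limit, and we pass to subsequences freely. Constants may depend on a bound for the ratio.

*Locating a tube.* Proposition 4.2 gives points $x_k$ outside the horoballs with $\beta_k(x_k)>\varepsilon_1$. By (3) and (4), for large $k$ the point $x_k$ lies in a Margulis tube. Its core length $\ell_k$ and the distance $r_k$ from $x_k$ to the core satisfy
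$$\ell_k\cosh r_k\le C\delta_k\le C\operatorname{sys}(M_k)\le C\ell_k .$$
So $\ell_k\to0$ and $r_k$ is bounded. Normalize so that the axis is $(0,\infty)$ and $x_k$ is bounded.

The radii of these tubes tend to infinity. Writing $r(x)$ for the distance to the axis, (3) and (4) give
$$\limsup_k\beta_k(x)^2\le C/\cosh r(x),\tag{16}$$
locally uniformly in $x$.

*The limit curve.* For large $r_*$, best fits exist over each compact subset of the connected region $\{r\ge r_*\}$, once $k$ is large. Conjugate $\rho_k$ so that the best fit at one fixed $g_0$ over this region is $1$. By (2), the best fits are then bounded in $k$, locally uniformly over the region.

Take a weak limit of the measures $d\varphi_k(z)\,d\sigma(z)$ on $\mathbb P^1\times\mathcal F$. It defines a boundary map $\varphi$. Since the best fits are bounded, $\varphi$ satisfies $\beta^2\le C/\cosh r$ on $\{r\ge r_*\}$. Lemma 4.1(a), applied to small discs in $\mathbb C^*$, shows that $\varphi$ is the Dirac mass at a regular curve $\psi:\mathbb C^*\to\mathcal F$. As the limit consists of Dirac masses, $\varphi_k\to\psi$ in measure.

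*Symmetry.* The cyclic groups of the tubes converge to a closed subgroup of $\mathbb C^*$. Its elements take all positive absolute values, because $\ell_k\to0$. So it contains a one-parameter group $\{e^{\zeta t}:t\in\mathbb R\}$ with $\operatorname{Re}\zeta=1$.

Suppose that elements $\gamma_k$ of the cyclic groups converge to $e^{\zeta t}$. Then $\rho_k(\gamma_k)$ is a best fit at $\gamma_kg_0$, so it is bounded. In the limit,
$$\psi(e^{\zeta t}z)=A(t)\psi(z)$$
for some $A(t)\in H$. The curve $\psi^1$ contains a projective frame, so $A(t)$ is unique and $A$ is a continuous homomorphism. Write $A(t)=\exp(\zeta tY)$. The identity theorem gives $\psi(e^w)=\exp(wY)\psi(1)$ for all $w\in\mathbb C$.

Hence $\exp(2\pi iY)$ is scalar, so $Y$ is diagonalizable and its eigenvalues differ by integers. Since $\psi^1$ lies in no hyperplane, the eigenvalues are distinct and $\psi^1(1)$ has a nonzero component in each eigenspace. Thus $\psi$ is an $H$-translate of some $\varphi_m$. Moreover $m\ne m^0$, since otherwise $\beta_k(x_k)\to0$.

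*The deficit.* For almost every $g$, the flags $\varphi_m(g\xi_i)$ are in general position. Indeed, the relevant Schur polynomial does not vanish near $(1,\dots,1)$. The cocycle $B$ is continuous at such quadruples, so $\theta_{\varphi_k}\to\theta_{\varphi_m}$ in $L^1_{\rm loc}(G)$.

A tube of length one and fixed radius about the axis is covered by $\lceil1/\ell_k\rceil$ pieces, each of which embeds in $M_k$ for large $k$. By (F3), the integral of $\theta_{\varphi_k}$ over it is at most $\lceil1/\ell_k\rceil\delta_k$. Let $k\to\infty$, and then let the radius tend to infinity. Proposition 7.1 and (15) give
$$\lim_k\frac{\delta_k}{\operatorname{sys}(M_k)}\ge\liminf_k\frac{\delta_k}{\ell_k}\ge E(m)\ge\pi\Big(n-\frac1n\Big).\qquad∎$$

## 8. Sharpness

We adapt the Dehn filling computation of Neumann–Zagier [NZ]. Let $M_0$ be cusped, and let $\gamma,\gamma'$ be a basis of one peripheral subgroup, with cusp shape $\tau$.

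Let $u\in\mathbb C^n$ be small, with $\sum u_i=0$. By (F5), there is a holomorphic family $\rho_u$ such that $\rho_u(\gamma)$ has eigenvalues $\pm e^{u_i}$, with one fixed sign, and the coordinates at the other cusps are unchanged. The coordinates (F5) change by $O(\|u\|^2)$, so $\rho_u=\tilde\iota+O(\|u\|^2)$.

Write $\rho_u(\gamma)=\pm\exp A_u$ and $\rho_u(\gamma')=\pm\exp A'_u$, where $A_0$ is regular nilpotent and $A_0'=\tau A_0$. The matrix $A_u$ has a cyclic vector and commutes with $A'_u$. Hence $A'_u=f_u(A_u)$ for a polynomial $f_u$ of degree less than $n$, holomorphic in $u$, with $f_u(x)=\tau x+O(\|u\|^2)$.

The subspaces $\ker\prod_{i\le j}(A_u-u_i)$ form an invariant flag that depends holomorphically on $u$. The diagonal entries of $A_u$ and $A'_u$ with respect to this flag are $u_i$ and
$$v_i=f_u(u_i)=\tau u_i+O(\|u\|^2).$$
At each other cusp the holonomy stays unipotent in $H$ and contains a regular unipotent element. Its invariant flag therefore varies holomorphically, and it contributes nothing to (F6). Integrating (F6) along the segment from $0$ to $u$, with the sign determined by $\delta\ge0$, gives
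$$I\operatorname{Vol}(M_0)-\mathcal B(\rho_u)=\tfrac12|\operatorname{Im}\tau|\,\|u\|^2+O(\|u\|^3).\tag{17}$$

**The exponent in Theorem B.** For real $u$,
$$\operatorname{tr}\operatorname{Ad}\rho_u(\gamma)-\operatorname{tr}\operatorname{Ad}\iota(\gamma)=\sum_{i,j}(e^{u_i-u_j}-1)\ge n\|u\|^2 .$$
So $\operatorname{dist}(\rho_u)\ge c\|u\|^2$, with $c$ depending on $M_0$, while $\delta(\rho_u)=O(\|u\|^2)$ by (17). This excludes every exponent $\alpha<1$. ∎

**Proof of Theorem A(4).** Let $M_0$ have one cusp, and let $M$ be its $(p,q)$-filling, with $|p+q\tau|\to\infty$. For large fillings the systole is the length $\ell$ of the core geodesic. By [NZ],
$$\ell\sim\frac{2\pi|\operatorname{Im}\tau|}{|p+q\tau|^2},\qquad\operatorname{Vol}(M_0)-\operatorname{Vol}(M)\sim\frac{\pi\ell}2 .$$

Take $m=(n,n-2,\dots,0)$. The ratio $q/(p+q\tau)$ is bounded, so the contraction principle gives a small solution of $pu+qv(u)=2\pi i(m-\bar m)$, with
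$$u=\frac{2\pi i\,(m-\bar m)}{p+q\tau}+O(|p+q\tau|^{-2}).$$
The eigenvalues of $pA_u+qA'_u$ are distinct and congruent modulo $2\pi i\mathbb Z$. So $\rho_u(\gamma^p\gamma'^q)$ is scalar, and $\rho_u$ descends to a representation $\rho:\pi_1M\to H$.

The Borel invariants of $\rho$ and $\rho_u$ are equal. Indeed, the filling solid torus has amenable fundamental group, so the bounded Borel class of $\rho$ lifts uniquely to a class relative to that solid torus. This lift restricts to the relative class that defines $\mathcal B(\rho_u)$.

By (17), $\mathcal B(\rho)=I\operatorname{Vol}(M_0)-\pi\|m\|^2\ell+o(\ell)$. Since $I/2=\|m^0\|^2$, the equality case of (15) gives
$$\delta(\rho)=\pi\big(\|m\|^2-\|m^0\|^2\big)\ell+o(\ell)=\pi\Big(n-\frac1n\Big)\ell+o(\ell).\qquad∎$$
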